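\documentclass[11pt]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Inelastic collisions for the modified Benjamin--Ono equation]
{Inelastic collisions of solitons\\ for the modified Benjamin--Ono equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the mass-critical nonlocal equation
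$$ u_t+\big(u^3-(-\partial_x^2)^{1/2}u\big)_x=0 \quad\text{in }\R\times\R $$
we study the collision of two solitons with arbitrary distinct speeds and
arbitrary signs. We prove that it is always inelastic. In fact, two solitons with
distinct speeds never emerge from it, even if radiation is allowed. The reason is
that a solution which splits into two solitons as $t\to+\infty$ has, in an
averaged sense, tails $A_\pm x^{-2}$ as $x\to\pm\infty$. The coefficients are
explicit, are conserved by the flow, and satisfy $|A_+|>|A_-|$. We also construct
multi-solitons with any number of distinct speeds, prove that every multi-soliton
approaches a modulated sum of solitons at the rate $t^{-3/2}$, and exclude elastic
collisions of $N\ge3$ solitons for almost all speeds.
\end{abstract}

\maketitle

\section{Introduction}

For a real function $u=u(t,x)$, we consider the modified Benjamin--Ono equation
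\begin{equation}\label{EQ}
u_t+(u^3-Du)_x=0,\qquad x\in\R .
\end{equation}
Here $D=(-\partial_x^2)^{1/2}=\cH\partial_x$, where
$$ \cH f(x):=\frac1\pi\,\mathrm{p.v.}\int_\R\frac{f(y)}{x-y}\,dy $$
is the Hilbert transform. By a solution we mean a maximal solution in the energy
space $H^{1/2}(\R)$, as given by the theory of Kenig and Takaoka \cite{KT}. It
conserves the mass and the energy
$$ M(u):=\frac12\int u^2,\qquad E(u):=\frac12\int u\,Du-\frac14\int u^4 .$$

Let $Q$ be the even positive ground state of
\begin{equation}\label{EQ Q}
DQ+Q=Q^3,
\end{equation}
which is unique and nondegenerate by \cite{FL}, and let $I:=\int Q=\int Q^3$. The
solitons of \eqref{EQ} are the functions $\pm Q_c(x-ct)$, where $c>0$ and
$Q_c(x):=c^{1/2}Q(cx)$. They all have mass $M(Q)$ and zero energy.

Given $0<c_1<\dots<c_N$ and $\sigma_1,\dots,\sigma_N\in\{-1,1\}$, we call a
solution an \emph{outgoing $N$-soliton} with these speeds and signs if it is
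defined for all large $t$ and
\begin{equation}\label{out}
\lim_{t\to+\infty}\Big\|u(t)-\sum_{j=1}^N\sigma_jQ_{c_j}(\cdot-y_j(t))
\Big\|_{H^{1/2}}=0
\end{equation}
for some functions $y_j$ with $|y_i(t)-y_j(t)|\to\infty$ for $i\ne j$. No rate of
convergence is required. The equation is invariant under
$u(t,x)\mapsto u(-t,-x)$, and we call $u$ an \emph{incoming $N$-soliton} if
$u(-t,-x)$ is an outgoing one.

\medskip
The question addressed here is whether two solitons can go through a collision
and come out of it, as they do for the integrable Benjamin--Ono equation. The
answer is negative for all speeds and signs.

\begin{thm}\label{TH}
Let $0<c_1<c_2$ and $\sigma_1,\sigma_2\in\{-1,1\}$. Then incoming $2$-solitons
with these speeds and signs exist, and none of them is an outgoing $N$-soliton,
for any $N\ge1$.

More strongly, if such a solution $u$ is defined for all times, there are no
speeds $0<c_1'<c_2'$, signs $\sigma_j'$ and functions $y_j$ such that
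\begin{equation}\label{weak}
u(t,\cdot+y_j(t))\rightharpoonup\sigma_j'Q_{c_j'}\quad\text{weakly in }H^{1/2}(\R)
\text{ as }t\to+\infty,\qquad j=1,2 .
\end{equation}
\end{thm}

We deduce this from a description of multi-solitons which holds for every $N$. It
involves the two numbers
\begin{equation}\label{def S}
S_0:=\sum_{i=1}^N\frac{\sigma_i}{c_i^{3/2}},\qquad
S_1:=\sum_{j=1}^N(-1)^{N-j}\sum_{i\ne j}\frac{\sigma_i}{c_i^{3/2}}\,
\frac{c_j^2\,(c_i+c_j)}{(c_j-c_i)^3}.
\end{equation}

\begin{thm}\label{TH2}
Let $0<c_1<\dots<c_N$ and $\sigma_1,\dots,\sigma_N\in\{-1,1\}$.
\begin{itemize}
\item[(i)] There exists an outgoing $N$-soliton with these speeds and signs.
\item[(ii)] For every such solution $u$ there are functions
$\gamma_j(t)=c_j+O(t^{-1})$ and $x_j(t)=c_jt+O(\log t)$ such that, for large $t$,
$$ \Big\|u(t)-\sum_{j=1}^N\sigma_jQ_{\gamma_j(t)}(\cdot-x_j(t))\Big\|_{H^{1/2}}
\le Ct^{-3/2}.$$
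\item[(iii)] For every such solution $u$, every $t$ in its interval of existence
and every $\phi\in C_c^\infty(\R\setminus\{0\})$,
\begin{equation}\label{tails}
\lim_{L\to\infty}L\int u(t,x)\,\phi\Big(\frac xL\Big)dx
=A_-\int_{-\infty}^0\frac{\phi(X)}{X^2}\,dX+A_+\int_0^\infty\frac{\phi(X)}{X^2}\,dX,
\end{equation}
where
\begin{equation}\label{def A}
A_-=\frac I\pi\,S_0,\qquad A_+=\frac I\pi\,(S_0-2S_1).
\end{equation}
\end{itemize}
\end{thm}

We call a solution an \emph{elastic collision} if it is both an incoming and an
outgoing $N$-soliton, with the same speeds and signs.

\begin{cor}\label{COR}
Let $N\ge3$. There is no elastic collision with $S_1\ne0$. If the signs alternate,
then $S_1\ne0$ for all speeds. For any choice of signs, $S_1\neq0$ on an open set
of speeds of full measure.
\end{cor}

We do not treat the speeds with $S_1=0$, nor asymptotic states with equal speeds.
We also do not determine whether the solutions in Theorem \ref{TH} blow up.

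\medskip
Let us describe the proof. Formula \eqref{tails} says that $u(t,x)$ behaves on
average like $A_\pm x^{-2}$ as $x\to\pm\infty$. Such coefficients are conserved by
the flow, so they are carried through the collision, about which nothing else needs
to be known. For $N=2$ an elementary computation gives
\begin{equation}\label{key}
|A_+|>|A_-| .
\end{equation}
An incoming $2$-soliton satisfies the reverse inequality, and hence it cannot be
outgoing.

To compute $A_\pm$, we write $u=\sum R_j+\eps$, where $R_j$ is the $j$th modulated
soliton. The tails of the $R_j$ account for $S_0$. Each soliton also feels the
tails of the others, which have size $t^{-2}$ at its position. We detect the effect
of this interaction on $\eps$ with a test function $P(t,x)$ which is close to
$\pm1$ between the solitons and changes sign across each of them. Near a soliton,
$P$ is modelled on the odd primitive of $\Lambda Q:=\frac12Q+xQ'$. Since the
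equation is mass-critical, this primitive is orthogonal to both $\Lambda Q$ and
$Q'$, so the modulation parameters drop out at main order. For $\psi$ supported
where $|x|$ is of order $L$, we find
\begin{equation}\label{idea}
\frac d{dt}\int\eps\,\psi P=\frac1{t^2}\sum_{j=1}^Nk_j\,\psi(c_jt)
+O\Big(\frac{\log t}{L\,t^{3/2}}\Big)
\end{equation}
with explicit constants $k_j$. Integrating up to $t=+\infty$ produces $S_1$.

Formula \eqref{idea} requires the decay of $\eps$ and the exact asymptotics of
$\int\eps R_j$. Most of our work goes into deriving these from the qualitative
assumption \eqref{out}. The difficulties are that the solitons are unstable and
that their interaction is larger than the quantity $\|\eps\|_{H^{1/2}}^2$ to be
estimated.

\bigskip
In the local case, the collision problem has been studied in depth. For the quartic
generalized Korteweg--de Vries equation, Martel and Merle proved inelasticity for
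very different speeds \cite{MM1}, for nearly equal speeds \cite{MM2}, and in an
explicit range of speeds \cite{MM3}. Mu\~noz \cite{Mu} treated general
nonlinearities for small solitons of very different sizes. Very recently, Liu and
Yang \cite{LY} removed the restriction on the two speeds in the quartic case. The
idea of comparing the behavior at spatial infinity dictated by the two ends of the
time axis comes from \cite{MM3}, where the tails are exponential. Algebraic tails
were used by Martel and Merle \cite{MM4}, together with channels of energy, to prove
inelasticity for the energy-critical wave equation in dimension five.

For nonlocal dispersion, the known results mostly concern one direction of time.
The Benjamin--Ono equation has explicit elastic multi-solitons \cite{Mat}. Eychenne
\cite{Ey} constructed outgoing multi-solitons for the subcritical fractional
Korteweg--de Vries equations, as a first step towards the collision problem. Lan and
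Wang \cite{LW} constructed strongly interacting ones for generalized Benjamin--Ono
equations with noncritical powers. For \eqref{EQ}, Martel and Pilod \cite{MP}
obtained a minimal mass blow-up solution and the instability of $Q$. We are not
aware of an earlier result on collisions for \eqref{EQ}, or of an earlier
construction of its multi-solitons.

Several of our tools are borrowed. Combining local masses and local energies with
decreasing weights is due to Martel \cite{Ma}. Monotonicity formulas for nonlocal
dispersion were developed in \cite{KM,KMR,MP,Ey}. Testing against primitives of
$\Lambda Q$ is a standard device for the critical generalized Korteweg--de Vries
equation \cite{MM0,MMR}. The existence proof follows the compactness scheme of
\cite{Ma}, with a shooting argument as in \cite{CMM,Ey}.

\bigskip
Section \ref{S:Q} contains the estimates on $Q$ and the decomposition of the
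solution. The fluxes of mass and energy between solitons are computed in Section
\ref{S:flux}, and the corresponding functionals are expanded in Section
\ref{S:exp}. This gives the decay of $\eps$ in Section \ref{S:decay}. Section
\ref{S:tail} is devoted to \eqref{idea} and \eqref{tails}, and Section \ref{S:ex}
to the construction of multi-solitons. Theorem \ref{TH} and Corollary \ref{COR} are
proved in Section \ref{S:end}. The appendix gives a formal interpretation of $S_1$.

\section{Estimates on the ground state and decomposition of the solution}\label{S:Q}

We write $(\cdot,\cdot)$ for the scalar product of $L^2(\R)$, $\|\cdot\|_p$ for the
norm of $L^p(\R)$, and
$$\|f\|^2:=(Df,f)+(f,f)$$
for the squared norm of $H^{1/2}(\R)$. Thus $\|f\|_p\le C_p\|f\|$ for
$2\le p<\infty$. Let $\cY$ be the space of smooth functions with
$|f^{(k)}(x)|\le C_k(1+|x|)^{-2-k}$ for all $k\ge0$, and let $\cL:=D+1-3Q^2$.

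We use the following known facts. By \cite{FL,KMR}, in the form collected in
\cite[Section 2.1]{MP},
\begin{equation}\label{Q facts}
Q\in\cY,\qquad E(Q)=0,\qquad \cL\Lambda Q=-Q,\qquad (Q,\Lambda Q)=0,
\end{equation}
and there is $\lambda>0$ such that, for all $f\in H^{1/2}(\R)$,
\begin{equation}\label{coer}
(\cL f,f)\ge\lambda\|f\|^2-\lambda^{-1}\big((f,Q)^2+(f,\Lambda Q)^2+(f,Q')^2\big).
\end{equation}
Calder\'on's commutator estimate \cite{Ca} states that, for Lipschitz $\zeta$,
\begin{equation}\label{cald}
\|[D,\zeta]f\|_2\le C\|\zeta'\|_\infty\|f\|_2 .
\end{equation}
By \cite{KT}, solutions of \eqref{EQ} are continuous in time with values in
$H^{1/2}$, depend continuously on their data, and can be continued as long as they
are bounded in $H^{1/2}$. On compact time intervals they are uniform limits in
$H^{1/2}$ of $H^\infty$ solutions.

Given $t\ge1$, we say that a function $h$ is \emph{slow} if $|h^{(k)}|\le Ct^{-k}$
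for $k=0,1,2$.

\begin{lem}\label{L:slow}
Let $f,g\in\cY$ be even and let $h$ be slow. Then, for $a\in\R$,
\begin{equation}\label{one}
\int h\,f(\cdot-a)=h(a)\int f+O(t^{-1}).
\end{equation}
If $|a-b|\ge t/C$, then
\begin{equation}\label{two}
\int h\,f(\cdot-a)\,g(\cdot-b)=h(a)\,g(a-b)\int f+h(b)\,f(b-a)\int g+O(t^{-3}).
\end{equation}
\end{lem}

\begin{proof}
Estimate \eqref{one} follows from the evenness of $f$ and the bound
$$|h(a+y)+h(a-y)-2h(a)|\le C\min\{1,y^2/t^2\}.$$
For \eqref{two}, take a slow function $\chi$ equal to $1$ within distance
$|a-b|/3$ of $a$ and to $0$ within the same distance of $b$. Then apply
\eqref{one} to the slow functions $t^2h\chi\,g(\cdot-b)$ and
$t^2h(1-\chi)f(\cdot-a)$.
\end{proof}

\begin{lem}\label{L:Q}
As $|x|\to\infty$,
$$ Q(x)=\frac I{\pi x^2}+O(|x|^{-3}),\qquad DQ(x)=-\frac I{\pi x^2}+O(|x|^{-3}),
\qquad \cH Q(x)=O(|x|^{-1}).$$
\end{lem}

\begin{proof}
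Let $t:=|x|$, and let $\chi\in C_c^\infty(-\frac12,\frac12)$ be equal to $1$ near
$0$. The function $f:=(1-\chi(\cdot/t))Q$ satisfies
$\|Df\|_\infty^2\le C\|f'\|_2\|f''\|_2\le Ct^{-6}$. Also, by \eqref{one},
$$ D(Q-f)(x)=-\frac1\pi\int Q(y)\,\frac{\chi(y/t)}{(x-y)^2}\,dy
=-\frac I{\pi x^2}+O(t^{-3}).$$
This proves the second formula. The first follows from \eqref{EQ Q}. The third
follows by integration, since $\cH Q\in H^1$ and $(\cH Q)'=DQ$.
\end{proof}

We now fix the speeds $c=(c_1,\dots,c_N)$ and the signs, and we set $c_0:=0$ and
$\ell:=\frac15\min_j(c_j-c_{j-1})$. Given $C^1$ functions
$\gamma=(\gamma_1,\dots,\gamma_N)$ and $\mathbf x=(x_1,\dots,x_N)$ of time, let
$$ R_j:=\sigma_jQ_{\gamma_j}(\cdot-x_j),\qquad R:=\sum_jR_j,\qquad \eps:=u-R,
\qquad G:=R^3-\sum_jR_j^3,$$
and $\Lambda_j:=\frac12+(x-x_j)\partial_x$. Since $DR_j=R_j^3-\gamma_jR_j$,
equation \eqref{EQ} becomes
\begin{equation}\label{EQ eps}
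\eps_t=\partial_x\big(D\eps-3R^2\eps-\cN-G\big)
+\sum_j\Big[(\dot x_j-\gamma_j)\,\partial_xR_j
-\frac{\dot\gamma_j}{\gamma_j}\,\Lambda_jR_j\Big],
\end{equation}
where $\cN:=3R\eps^2+\eps^3$. We impose the conditions
\begin{equation}\label{orto}
(\eps,\partial_xR_j)=(\eps,\Lambda_jR_j)=0,\qquad j=1,\dots,N.
\end{equation}
This is possible whenever $u(t)$ is close to a sum of distant solitons
$\sigma_jQ_{c_j}$. Indeed $(Q',\Lambda Q)=0$, so the Jacobian of \eqref{orto} with
respect to $(\mathbf x,\gamma)$ is close to a fixed invertible diagonal matrix. The
implicit function theorem then gives locally unique parameters. They are $C^1$ in
time, because $u\in C^1_tH^{-3/2}$ and $Q\in\cY$. Differentiating \eqref{orto} and
using \eqref{EQ eps}, we obtain
\begin{equation}\label{mod}
|\dot\gamma|+|\dot{\mathbf x}-\gamma|\le C\big(\|\eps\|+\|G\|_2\big).
\end{equation}

Let $\mu(t):=|\gamma(t)-c|$, let $\delta\in(0,\ell/2)$ be small, and let
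$1/\delta\le T_0\le T_1\le+\infty$. We shall work under the following hypothesis:
\begin{equation}\label{H}\tag{H}
\begin{cases}
\text{for all finite }t\in[T_0,T_1],\ \eqref{orto}\text{ holds},\
\|\eps\|+\mu\le\delta\ \text{ and }\ |\mathbf x/t-c|\le\delta;\\
\|\eps\|+\mu\text{ vanishes at }T_1\text{ (in the limit, if }T_1=+\infty).
\end{cases}
\end{equation}
An outgoing $N$-soliton satisfies \eqref{H} with $T_1=+\infty$ and $T_0$ large.
Indeed, \eqref{out} gives $\|\eps\|+\mu+\|G\|_2\to0$, and then
$\dot{\mathbf x}\to c$ by \eqref{mod}. The case $T_1<+\infty$ will serve for the
construction.

Up to Proposition \ref{P:decay} included, we assume \eqref{H}, and the constants do
not depend on $u$, $\delta$, $T_0$ or $T_1$. We use the notation
$$ x_{ji}:=x_j-x_i,\qquad m_j:=\int R_j=\sigma_jI\gamma_j^{-1/2},\qquad
b_j:=\sum_{i\ne j}R_i(x_j),\qquad q_j:=(\eps,R_j),$$
and, with the scaling parameter frozen,
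$$ \bar R_j:=\sigma_jQ_{c_j}(\cdot-x_j),\qquad \bar m_j:=\sigma_jIc_j^{-1/2},\qquad
\cL_j:=D+c_j-3\bar R_j^2 .$$
We have $\int R_j^3=\gamma_jm_j$ and $\int DR_j=0$. For $i\ne j$, Lemma \ref{L:Q}
gives
\begin{equation}\label{inter}
R_i(x_j)=\frac{m_i}{\pi\gamma_ix_{ji}^2}+O(t^{-3}),\qquad
DR_i(x_j)=-\frac{m_i}{\pi x_{ji}^2}+O(t^{-3}).
\end{equation}
Every monomial of $G$ contains two different solitons, so
\begin{equation}\label{G}
\|G\|_1+\|G\|_2\le Ct^{-2}.
\end{equation}

Set $w:=Du-u^3$, so that $u_t=w_x$. At the scale $t$, the functions $u$ and $w$
look like sums of Dirac masses.

\begin{lem}\label{L:dirac}
Let $\omega(t):=t^{-1}+t^{1/2}\|\eps(t)\|$. For every $h\in H^3(\R)$,
$$ \Big|\int u\,h\Big(\frac xt\Big)-\sum_jm_j\,h\Big(\frac{x_j}t\Big)\Big|
+\Big|\int w\,h\Big(\frac xt\Big)+\sum_j\gamma_jm_j\,h\Big(\frac{x_j}t\Big)\Big|
\le C\omega\,\|h\|_{H^3}.$$
\end{lem}

\begin{proof}
Let $\|h\|_{H^3}=1$, so that $h(\cdot/t)$ is slow. The first term is bounded by
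\eqref{one} and the Cauchy--Schwarz inequality. For the second, we have
$$ \Big|\int Du\;h(x/t)\Big|=\frac1t\Big|\int u\,(Dh)(x/t)\Big|
\le\frac Ct\big(1+t^{1/2}\|\eps\|\big)\le C\omega .$$
Moreover $\|u^3-\sum R_j^3\|_1\le C(t^{-2}+\|\eps\|)$, and \eqref{one} applies to
each $R_j^3$.
\end{proof}

\section{Estimates on the fluxes of mass and energy}\label{S:flux}

For $1\le k<N$, fix $\eta_k\in C_c^\infty(c_k+2\ell,\,c_{k+1}-2\ell)$ with
$\int\eta_k^2=1$, and let
$$ \theta_k(t,x):=\int_{x/t}^\infty\eta_k^2 .$$
Set also $\theta_0:=0$ and $\theta_N:=1$. Thus $\theta_k$ equals $1$ near the first
$k$ solitons and $0$ near the others. We define
$$ M_k(t):=\frac12\int\theta_ku^2,\qquad
E_k(t):=\frac12\int\theta_k\,u\,Du-\frac14\int\theta_ku^4 ,$$
and we measure errors by
$$ r(t):=t^{-4}+t^{-5/2}\|\eps\|+t^{-2}\|\eps\|^2 .$$

\begin{pro}\label{P:mono}
Let $1\le k<N$ and $\alpha,\beta>0$. If $\delta$ is small enough, then, in the
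sense of distributions,
\begin{equation}\label{mono}
\frac d{dt}\big(\alpha E_k+\beta M_k\big)\ge
\sum_{i\le k<j}\frac{m_im_j}{\pi x_{ji}^3}\big(\alpha(\gamma_i+\gamma_j)-2\beta\big)-Cr .
\end{equation}
The constant $C$ and the smallness of $\delta$ may depend on $\alpha$ and $\beta$.
\end{pro}

\begin{proof}
The argument does not use \eqref{orto}. We may therefore keep $R$ fixed, replace
$u$ by a nearby $H^\infty$ solution, and pass to the limit in the time-integrated
inequality. Write $\theta:=\theta_k$ and $\eta:=t^{-1/2}\eta_k(x/t)$, so that
$\theta_x=-\eta^2$ and $\theta_t=\frac xt\eta^2$.

\smallskip
\emph{Step 1: two identities.} The commutator $[\cH,\theta]$ has the symmetric
kernel
$$ K(x,y):=\frac{\theta(y)-\theta(x)}{\pi(x-y)} .$$
Since $\cH$ is skew-adjoint, integration by parts gives
$$\int\theta u\,\partial_xDu=\int\eta^2u\,Du+\frac12\big(u_x,[\cH,\theta]u_x\big).$$
Therefore
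\begin{equation}\label{dM}
\dot M_k=\frac12\int\frac xt\eta^2u^2+\int\eta^2u\,Du-\frac34\int\eta^2u^4
+\frac12\iint K_{xy}\,u(x)\,u(y).
\end{equation}
The $L^2$ gradient of $E_k$ with respect to $u$ is $\theta w+\frac12[D,\theta]u$,
and
$$\partial_x[D,\theta]u=\theta_xDu+\theta_{xx}\cH u+\partial_x^2[\cH,\theta]u .$$
Using $u_t=w_x$, we get
\begin{equation}\label{dE}
\begin{split}
\dot E_k={}&\frac12\int\frac xt\eta^2u\,Du-\frac14\int\frac xt\eta^2u^4
+\frac12\int\eta^2(w^2+w\,Du)+\int\eta\eta_x\,w\,\cH u\\
&-\frac12\iint K_{xx}\,w(x)\,u(y).
\end{split}
\end{equation}

\smallskip
\emph{Step 2: the double integrals.} We have $K(x,y)=t^{-1}K^0(x/t,y/t)$, where
$$K^0(X,Y)=\frac1\pi\int_0^1\eta_k^2(sX+(1-s)Y)\,ds .$$
This function is smooth, and it vanishes unless the segment between $X$ and $Y$
meets the support of $\eta_k$. In particular $|X|+|Y|\le C(1+|X-Y|)$ on its
support. For $|X-Y|\ge1$, any derivative of $K^0$ of positive order is a sum of
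terms $O(|X-Y|^{-2})$, and of terms $O(|X-Y|^{-1})$ supported where $X$ or $Y$ is
bounded. Hence $K^0_{XY}$ and $K^0_{XX}$ belong to $H^6(\R^2)$, and they define
bounded bilinear forms on $H^{-3}(\R)$.

By Lemma \ref{L:dirac}, the functions $X\mapsto t\,u(t,tX)$ and
$X\mapsto t\,w(t,tX)$ are within $C\omega$, in $H^{-3}$, of sums of Dirac masses at
the points $x_j/t$, with weights $m_j$ and $-\gamma_jm_j$ respectively. Replacing
them by these masses changes the double integrals by at most
$Ct^{-3}(\omega+\omega^2)\le Cr$. Near $(x_i,x_j)$, we have $K=0$ if $i,j\le k$ or
$i,j>k$, and $K=1/(\pi|x-y|)$ otherwise. Consequently
\begin{align*}
\frac12\iint K_{xy}\,u(x)u(y)&=-\sum_{i\le k<j}\frac{2m_im_j}{\pi x_{ji}^3}+O(r),\\
-\frac12\iint K_{xx}\,w(x)u(y)&=\sum_{i\le k<j}
\frac{(\gamma_i+\gamma_j)m_im_j}{\pi x_{ji}^3}+O(r).
\end{align*}

\smallskip
\emph{Step 3: the single integrals.} Let $n_0:=\|\eta u\|_2$ and
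$n_1:=\|\eta Du\|_2$. The support of $\eta$ has length $O(t)$. On it,
$|R|+|DR|\le Ct^{-2}$, $|R_x|\le Ct^{-3}$ and $|\cH R|\le Ct^{-1}$. Also
$|\eta_x|\le Ct^{-3/2}$. We use these bounds for $R$, recalling that
$\|D(\eta R)\|_2=\|(\eta R)_x\|_2$, and we use \eqref{cald} for $\eps$. This gives
\begin{equation}\label{comm}
\|[D,\eta]u\|_2+\|\eta_x\cH u\|_2\le C\big(t^{-2}+t^{-3/2}\|\eps\|\big)\le C\sqrt r .
\end{equation}
The same holds with $\sqrt{x/t}\,\eta$ in place of $\eta$. Since $D\ge0$, it follows
that
$$ \int\eta^2u\,Du\ge-Cn_0\sqrt r,\qquad \int\frac xt\eta^2u\,Du\ge-Cn_0\sqrt r .$$
By \eqref{comm} again,
$\|\eta u\|_\infty\le C\|\eta u\|_{H^1}\le C(n_0+n_1+\sqrt r)$. The $L^2$ and $L^4$
norms of $u$ on the support of $\eta$ are $O(\delta)$. Hence
$$ \int\eta^2(u^4+u^6)\le C\delta^2(n_0^2+n_1^2+r),\qquad
\Big|\int\eta\eta_x\,w\,\cH u\Big|\le C(n_0+n_1+\sqrt r)\sqrt r .$$
Finally $w^2+w\,Du\ge(Du)^2-\frac54u^6$, and $x/t\ge c_1$ on the support of $\eta$.
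So the single integrals in $\alpha\dot E_k+\beta\dot M_k$ add up to at least
$$ \frac{\beta c_1}2n_0^2+\frac\alpha2n_1^2-C\delta^2(n_0^2+n_1^2)
-C(n_0+n_1)\sqrt r-Cr .$$
For small $\delta$ this is bounded below by $-Cr$, and \eqref{mono} follows.
\end{proof}

\section{Expansion of the localized functionals}\label{S:exp}

Let $a_j:=c_j^{-2}$. With the convention $c_{N+1}=+\infty$, define the positive
numbers $\alpha_k:=c_k^{-2}-c_{k+1}^{-2}$ and $\beta_k:=c_k^{-1}-c_{k+1}^{-1}$, and
set
$$ \cF(u):=\sum_{k=1}^N(\alpha_kE_k+\beta_kM_k)
=\frac12\int\Phi\,u\,Du-\frac14\int\Phi\,u^4+\frac12\int\Psi\,u^2 .$$
Here $\Phi=\sum_ja_j(\theta_j-\theta_{j-1})$ and
$\Psi=\sum_ja_jc_j(\theta_j-\theta_{j-1})$. These functions are slow, and
$\Phi=a_j$, $\Psi=a_jc_j$ for $|x-x_j|\le\ell t$. We subtract from $\cF$ the
contribution of the isolated solitons and that of their interaction:
$$ \cG(t):=\cF(u(t))-M(Q)\sum_j\frac1{c_j}-V(t),\qquad
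V:=-\sum_{i<j}\frac{(a_i+a_j)\,\bar m_i\bar m_j}{2\pi x_{ji}^2}.$$

\begin{lem}\label{L:exp}
We have
\begin{equation}\label{exp M}
M_k=k\,M(Q)+\sum_{j\le k}(q_j+m_jb_j)+O(\|\eps\|^2+t^{-3}).
\end{equation}
Moreover, there is $\lambda_1>0$ such that, for small $\delta$,
\begin{align}
|\cG|&\le C\big(\|\eps\|^2+\mu\|\eps\|+t^{-2}\mu+t^{-3}\big),\label{G up}\\
\cG&\ge\lambda_1\|\eps\|^2-C\big(|q|^2+\mu|q|+t^{-2}\mu+t^{-3}\big).\label{G low}
\end{align}
\end{lem}

\begin{proof}
The $L^2$ norms of $R_j$ and $DR_j$ on $\{|x-x_j|\ge\ell t\}$ are $O(t^{-3/2})$.
With \eqref{two}, this gives
$$\frac12\int\theta_kR^2=kM(Q)+\sum_{j\le k}m_jb_j+O(t^{-3}),\qquad
\int\theta_kR\,\eps=\sum_{j\le k}q_j+O(t^{-3/2}\|\eps\|),$$
and \eqref{exp M} follows. We now expand $\cF(R+\eps)$ in powers of $\eps$.

\smallskip
\emph{Order zero.} Since $E(R_j)=0$, we have $\cF(R_j)=c_j^{-1}M(Q)+O(t^{-3})$. The
function $DQ=Q^3-Q$ is even, belongs to $\cY$ and has zero integral. So \eqref{two}
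and \eqref{inter} give, summing over ordered pairs,
\begin{align*}
\frac12\sum_{i\ne j}\int\Phi\,R_j\,DR_i
&=-\sum_{i\ne j}\frac{a_jm_im_j}{2\pi x_{ji}^2}+O(t^{-3}),\\
-\frac14\int\Phi\Big(R^4-\sum_jR_j^4\Big)&=-\sum_ja_j\gamma_jm_jb_j+O(t^{-3}),\\
\frac12\sum_{i\ne j}\int\Psi\,R_iR_j&=\sum_ja_jc_jm_jb_j+O(t^{-3}).
\end{align*}
In the second line, the monomials other than $R_j^3R_i$ contribute $O(t^{-4})$.
Hence
$$\cF(R)=M(Q)\sum_jc_j^{-1}+V+O(t^{-2}\mu+t^{-3}).$$

\emph{Order one.} The gradient of $\cF$ at $R$ is
$$\sum_j(\Psi-\gamma_j\Phi)R_j-\Phi G+\tfrac12[D,\Phi]R .$$
The function $[D,\Phi]R_j=D((\Phi-a_j)R_j)-(\Phi-a_j)DR_j$ is $O(t^{-3/2})$ in
$L^2$. So the linear term equals
$\sum_ja_j(c_j-\gamma_j)q_j+O(t^{-3/2}\|\eps\|)$.

\smallskip
\emph{Order two.} Let $\zeta_j:=(\theta_j-\theta_{j-1})^{1/2}$. This is the square
root of a nonnegative function whose second derivative is $O(t^{-2})$, so
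$|\partial_x\zeta_j|\le C/t\le C\delta$. Also
$\zeta_j^2|R^2-\bar R_j^2|\le C\delta$. By \eqref{cald}, the quadratic term equals
$$\frac12\sum_ja_j\big(\cL_j(\zeta_j\eps),\zeta_j\eps\big)+O(\delta\|\eps\|^2),$$
and $\sum_j\|\zeta_j\eps\|^2=(1+O(\delta))\|\eps\|^2$. By \eqref{orto}, the scalar
products of $\zeta_j\eps$ with $\partial_x\bar R_j$ and $\Lambda_j\bar R_j$ are
$O(\delta\|\eps\|)$, while $(\zeta_j\eps,\bar R_j)=q_j+O(\delta\|\eps\|)$. Thus, by
\eqref{coer} and scaling, the quadratic term is at least
$2\lambda_1\|\eps\|^2-C|q|^2$ for some $\lambda_1>0$. It is also $O(\|\eps\|^2)$.

The terms of higher order are $O(\|\eps\|^3)$. Adding the contributions and using
Young's inequality, we obtain \eqref{G up} and \eqref{G low}.
\end{proof}

\section{Decay of the remainder}\label{S:decay}

For $0\le k\le N$, let
$$ \Gamma_k:=-\sum_{i\le k<j}\frac{2m_im_j}{\pi x_{ji}^3},\qquad
Z_k(t):=M_k(T_1)-M_k(t)-\int_t^{T_1}\Gamma_k,\qquad Z:=\max_k|Z_k| .$$
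If $T_1=+\infty$, then $M_k(T_1)$ stands for the limit $kM(Q)$ given by
\eqref{exp M}. Notice that $Z_0=Z_N=0$.

\begin{pro}\label{P:decay}
If $\delta$ is small enough and \eqref{H} holds, then, on $[T_0,T_1]$,
$$ \|\eps\|\le Ct^{-3/2},\qquad \mu+|\dot{\mathbf x}-c|\le Ct^{-1},\qquad
|\dot\gamma|+|\dot{\mathbf x}-\gamma|\le Ct^{-3/2},\qquad Z\le Ct^{-3}.$$
\end{pro}

\begin{proof}
Let $\bar\eps(t)$ and $\bar\mu(t)$ be the suprema of $\|\eps\|$ and $\mu$ on
$[t,T_1]$, and let
$$ \cE(t):=t^{-3}+t^{-3/2}\bar\eps(t)+t^{-1}\bar\eps(t)^2+t^{-2}\bar\mu(t).$$
This function is nonincreasing.

\smallskip
\emph{Step 1: the energy estimate.} We sum \eqref{mono} over $k$, with
$(\alpha,\beta)=(\alpha_k,\beta_k)$, and recall that $E_N$ and $M_N$ are conserved.
For $i<j$, the coefficient of $m_im_j/(\pi x_{ji}^3)$ in the result is
$$ (a_i-a_j)(\gamma_i+\gamma_j)-2(a_ic_i-a_jc_j)
=(a_i+a_j)(\gamma_j-\gamma_i)+O(\mu).$$
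On the other hand, by \eqref{mod} and \eqref{G},
$$\dot V=\sum_{i<j}\frac{m_im_j}{\pi x_{ji}^3}(a_i+a_j)(\gamma_j-\gamma_i)
+O(r+t^{-3}\mu).$$
So the terms of order $t^{-3}$ cancel, and $\dot\cG\ge-C(r+t^{-3}\mu)$.

Let $\lambda_0:=\frac12\min_k\beta_k$. We repeat the computation with one of the
$\beta_k$ replaced by $\beta_k\pm\lambda_0$, which is still positive. This gives
$$ \dot\cG\pm\lambda_0(\dot M_k-\Gamma_k)\ge-C(r+t^{-3}\mu).$$
We integrate from $t$ to $T_1$ and use \eqref{G up} at $T_1$. Since both signs and
every $k$ are allowed, we get $\cG+\lambda_0Z\le C\cE$. Then, by \eqref{G low},
\begin{equation}\label{pre}
\lambda_1\|\eps\|^2+\lambda_0Z\le C\cE+C(|q|+\mu)|q| .
\end{equation}
Formula \eqref{exp M}, used at $t$ and at $T_1$, shows that
$|q|\le C(t^{-2}+Z+\|\eps\|^2)$. Since $|q|+\mu\le C(\|\eps\|+\mu)\le C\delta$, the
last term of \eqref{pre} is at most $C\cE+C\delta(Z+\|\eps\|^2)$. Hence
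\begin{equation}\label{main}
\|\eps\|^2+Z\le C\cE .
\end{equation}
Taking the supremum over $[t,T_1]$ and absorbing the terms in $\bar\eps$, we
conclude that
\begin{equation}\label{eps mu}
\bar\eps^{\,2}\le C\big(t^{-3}+t^{-2}\bar\mu\big).
\end{equation}
In particular $\bar\eps\le Ct^{-1}$.

\smallskip
\emph{Step 2: the scaling parameters.} The bound \eqref{mod} on $\dot\gamma$ is too
weak to improve on this, so we use the local integral of $u$ instead. Take
$g\in C_c^\infty(c_j-2\ell,c_j+2\ell)$ equal to $1$ on $[c_j-\ell,c_j+\ell]$, and
let $B(t):=\int u\,g(x/t)$. Then
$$\dot B=-\frac1t\int u\,\frac xt\,g'\Big(\frac xt\Big)
-\frac1t\int w\,g'\Big(\frac xt\Big).$$
Since $g'$ vanishes at all the points $x_i/t$, Lemma \ref{L:dirac} gives
$B=m_j+O(\omega)$ and $|\dot B|\le C\omega/t$. Therefore, for $t<t'$,
\begin{equation}\label{mm}
|m_j(t)-m_j(t')|\le C\Big(\omega(t)+\omega(t')+\int_t^{t'}\frac{\omega(s)}s\,ds\Big).
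\end{equation}

\smallskip
\emph{Step 3: iteration.} Suppose that $\bar\eps\le\kappa t^{-\nu}$ on $[T_0,T_1]$,
with $\kappa\ge1$ and $\nu\in[1,\frac32]$. Then $\omega\le2\kappa t^{1/2-\nu}$. We
let $t'\to T_1$ in \eqref{mm} and recall that $m_j=\sigma_jI\gamma_j^{-1/2}$. This
gives
\begin{equation}\label{mu}
\bar\mu\le C\kappa\,t^{1/2-\nu}.
\end{equation}
By \eqref{eps mu}, it follows that $\bar\eps\le C_1\sqrt\kappa\,t^{-(\nu+3/2)/2}$,
with $C_1\ge1$ independent of $\kappa$ and $\nu$. We iterate this, starting from
$\nu=1$. The exponents tend to $3/2$ and the constants tend to $C_1^2$. Hence
$\bar\eps\le C_1^2t^{-3/2}$. The other estimates follow from \eqref{mu},
\eqref{mod} and \eqref{main}.
\end{proof}

Proposition \ref{P:decay} with $T_1=+\infty$ proves Theorem \ref{TH2}(ii). It also
gives the main order of the two quantities needed in the next section.

\begin{cor}\label{C:qb}
For an outgoing $N$-soliton,
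\begin{align*}
b_j&=\frac1{\pi t^2}\sum_{i\ne j}\frac{\bar m_i}{c_i(c_j-c_i)^2}+O(t^{-3}\log t),\\
q_j&=-\frac{c_j\bar m_j}{\pi t^2}\sum_{i\ne j}\frac{\bar m_i}{c_i(c_j-c_i)^3}
+O(t^{-3}\log t).
\end{align*}
\end{cor}

\begin{proof}
We have $x_{ji}=(c_j-c_i)t+O(\log t)$, so the first formula follows from
\eqref{inter}. Next, $\Gamma_j-\Gamma_{j-1}=\sum_{i\ne j}2m_im_j/(\pi x_{ji}^3)$.
Since $Z+\|\eps\|^2\le Ct^{-3}$, formula \eqref{exp M} gives
$$ q_j+m_jb_j=-\int_t^\infty(\Gamma_j-\Gamma_{j-1})+O(t^{-3})
=-\frac1{\pi t^2}\sum_{i\ne j}\frac{\bar m_i\bar m_j}{(c_j-c_i)^3}+O(t^{-3}\log t).$$
We conclude by means of the identity
$\frac1{(c_j-c_i)^3}+\frac1{c_i(c_j-c_i)^2}=\frac{c_j}{c_i(c_j-c_i)^3}$.
\end{proof}

\section{The behavior at spatial infinity}\label{S:tail}

We first show that the limit in \eqref{tails} does not depend on time.

\begin{lem}\label{L:inv}
Let $u$ be any solution of \eqref{EQ} defined on $[t_1,t_2]$, and let
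$\phi\in C_c^\infty(\R\setminus\{0\})$. Then
$$\lim_{L\to\infty}L\int\big(u(t_2,x)-u(t_1,x)\big)\,\phi(x/L)\,dx=0 .$$
\end{lem}

\begin{proof}
Let $\phi_L:=\phi(\cdot/L)$. Then
$\frac d{dt}(u,\phi_L)=-(u,D\phi_L')+(u^3,\phi_L')$, and so
$$ L\,\Big|\frac d{dt}(u,\phi_L)\Big|\le CL^{-1/2}\|u\|_2+C\int_{|x|\ge L/C}|u|^3 .$$
The claim follows by dominated convergence.
\end{proof}

In the rest of this section, $u$ is a fixed outgoing $N$-soliton, and the constants
may depend on it. Let
$$\rho(y):=-\frac4I\int_0^y\Lambda Q .$$
Integration by parts gives $\int\Lambda Q=-I/2$ and $3\int Q^2\Lambda Q=I/2$. Thus
$\rho$ is odd, $\rho'\in\cY$, and $\rho(y)=\pm1+O(|y|^{-1})$ as $y\to\pm\infty$. By
\eqref{Q facts}, we also have $\cL\rho'=4Q/I$. Set
$\rho_j:=\rho(c_j(x-x_j(t)))$ and $\rho_j':=\partial_x\rho_j$. By scaling,
\begin{equation}\label{rho}
\cL_j\rho_j'=\frac{4c_j}{\bar m_j}\,\bar R_j,\qquad
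3(\bar R_j^2,\rho_j')=-2c_j,\qquad (\bar R_j,\rho_j')=0,\qquad
\int\rho_j\,\Lambda_jR_j=0 .
\end{equation}
The third identity is $(Q,\Lambda Q)=0$, and the fourth holds by parity. With
$s_j:=(-1)^{N-j}$, we define
$$ P:=\frac{1+(-1)^N}2+\sum_js_j\rho_j .$$
Then $P$ is bounded, $P(t,+\infty)=1$, $P(t,-\infty)=(-1)^N$, and
\begin{equation}\label{P}
|P-s_j\rho_j|\le Ct^{-1}\qquad\text{for }|x-x_j|\le\ell t .
\end{equation}

\begin{pro}\label{P:test}
Let $L\ge2$ and $C_2\ge1$. Let $\psi$ be smooth, supported in
$\{L/C_2\le|x|\le C_2L\}$, with $|\psi^{(n)}|\le C_2L^{-n}$ for $n=0,1,2$. Then
\eqref{idea} holds for $t\ge T_0$, with
$$ k_j:=\frac{2I}\pi\,s_j\sum_{i\ne j}\frac{\sigma_i}{c_i^{3/2}}\,
\frac{c_j(c_i+c_j)}{(c_j-c_i)^3}.$$
The constant in the error term depends only on $u$ and $C_2$.
\end{pro}

\begin{proof}
Let $\Theta:=\psi P$ and $\psi_j:=\psi(x_j(t))$. Since $\psi(0)=0$,
\begin{equation}\label{psi}
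|\psi_j|\le Ct/L,\qquad |\psi(x)-\psi_j|\le C|x-x_j|/L .
\end{equation}
We write
$$\Theta_x=\sum_js_j\psi_j\rho_j'+\Xi,\qquad
\Xi:=\psi'P+\sum_js_j(\psi-\psi_j)\rho_j' .$$
By \eqref{psi} and $\rho'\in\cY$,
\begin{equation}\label{Xi}
\|\Xi\|_\infty+\|\Xi_x\|_2+\|(\psi-\psi_j)\rho_j'\|_2\le C/L .
\end{equation}
Equation \eqref{EQ eps} gives $\frac d{dt}(\eps,\Theta)=J_1+J_2-J_3-J_4$, where
\begin{align*}
J_1&:=\big(\eps,\,\Theta_t-(D-3R^2)\Theta_x\big),& J_2&:=(G+\cN,\Theta_x),\\
J_3&:=\sum_j(\dot x_j-\gamma_j)(R_j,\Theta_x),&
J_4&:=\sum_j\frac{\dot\gamma_j}{\gamma_j}(\Lambda_jR_j,\Theta).
\end{align*}
We estimate these terms using Proposition \ref{P:decay}.

\smallskip
\emph{The term $J_1$.} We have $\Theta_t=-\sum_js_j\dot x_j\psi\rho_j'$. Since
$|\dot x_j-c_j|\le C/t$, estimates \eqref{psi} and \eqref{Xi} show that $\Theta_t$
is within $C/L$ of $-\sum_js_jc_j\psi_j\rho_j'$ in $L^2$. Moreover,
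$\|(D-3R^2)\Xi\|_2\le C/L$ and $\|(R^2-\bar R_j^2)\rho_j'\|_2\le C/t$. Hence, by
\eqref{psi}, \eqref{rho} and $\|R_j-\bar R_j\|_2\le C/t$,
$$ J_1=-\sum_js_j\psi_j(\eps,\cL_j\rho_j')+O\Big(\frac{\|\eps\|}L\Big)
=-\sum_js_j\psi_j\,\frac{4c_j}{\bar m_j}\,q_j+O\Big(\frac1{L\,t^{3/2}}\Big).$$

\emph{The term $J_2$.} We have $\|\cN\|_1\le Ct^{-3}$ and
$\|\Theta_x\|_\infty\le Ct/L$. With \eqref{G} and \eqref{Xi}, this gives
$|(\cN,\Theta_x)|+|(G,\Xi)|\le CL^{-1}t^{-2}$. For $|x-x_j|\le\ell t$,
$$G=3R_j^2\big(b_j+O(t^{-3}|x-x_j|)\big)+O(t^{-4}),$$
and the complementary region contributes $O(t^{-4})$ to $(G,\rho_j')$, by
\eqref{G}. So $(G,\rho_j')=-2c_jb_j+O(t^{-3})$ by \eqref{rho}, and
$$ J_2=-\sum_j2s_j\psi_jc_jb_j+O(L^{-1}t^{-2}).$$

\emph{The term $J_3$.} By \eqref{rho}, $(R_j,\rho_j')=O(t^{-1})$. For $i\ne j$,
$(R_j,\rho_i')=O(t^{-2})$. Thus $|(R_j,\Theta_x)|\le C/L$, and
$|J_3|\le CL^{-1}t^{-3/2}$.

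\smallskip
\emph{The term $J_4$.} By \eqref{rho} and \eqref{P},
$|\int P\,\Lambda_jR_j|\le C/t$. Hence $|\psi_j\int P\,\Lambda_jR_j|\le C/L$. By
Taylor's formula,
\begin{align*}
\int|\psi-\psi_j|\,|\Lambda_jR_j|
&\le C\int_{|y|\le L}\frac{|\psi'(x_j)|\,|y|+L^{-2}y^2}{1+y^2}\,dy
+C\int_{|y|>L}\frac{dy}{y^2}\\
&\le C|\psi'(x_j)|\log L+\frac CL .
\end{align*}
If $\psi'(x_j)\ne0$, then $L\le Ct$. So the last expression is at most
$CL^{-1}\log t$, and $|J_4|\le CL^{-1}t^{-3/2}\log t$.

\smallskip
Finally, since $\bar m_i/c_i=I\sigma_ic_i^{-3/2}$, Corollary \ref{C:qb} gives
\begin{align*}
-s_j\Big(\frac{4c_j}{\bar m_j}q_j+2c_jb_j\Big)
&=\frac{s_j}{\pi t^2}\sum_{i\ne j}\frac{\bar m_i}{c_i}
\Big(\frac{4c_j^2}{(c_j-c_i)^3}-\frac{2c_j}{(c_j-c_i)^2}\Big)+O(t^{-3}\log t)\\
&=\frac{k_j}{t^2}+O(t^{-3}\log t).
\end{align*}
Together with \eqref{psi} and $\psi_j=\psi(c_jt)+O(L^{-1}\log t)$, this proves
\eqref{idea}.
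\end{proof}

\begin{proof}[Proof of Theorem \ref{TH2}(iii)]
Fix $\phi\in C_c^\infty(\R\setminus\{0\})$ and $T\ge T_0$. For large $L$, let
$$\psi(x):=\frac{\phi(x/L)}{P(T,x)} $$
on the support of $\phi(\cdot/L)$, and $\psi:=0$ elsewhere. On this support,
$P(T,\cdot)=\pm1+O(L^{-1})$ and $\partial_x^nP(T,\cdot)=O(L^{-1-n})$ for $n=1,2$.
So, once $L$ is large in terms of $T$, the function $\psi$ satisfies the
assumptions of Proposition \ref{P:test} with $C_2$ depending only on $\phi$. It also
vanishes on $[0,c_NT]$, and therefore
$$\int_T^\infty\frac{\psi(c_jt)}{t^2}\,dt=c_j\int_0^\infty\frac{\psi(x)}{x^2}\,dx .$$
We integrate \eqref{idea} on $[T,\infty)$. For fixed $L$, we have
$(\eps,\psi P)\to0$ as $t\to\infty$. Since $\sum_jc_jk_j=2IS_1/\pi$, we obtain
$$ L\int\eps(T,x)\,\phi(x/L)\,dx
=-\frac{2I}\pi S_1\int_0^\infty\frac{\phi(X)}{P(T,LX)}\,\frac{dX}{X^2}
+O(T^{-1/2}\log T).$$
As $L\to\infty$, we have $P(T,LX)\to1$ for $X>0$. Also, by Lemma \ref{L:Q},
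$$\lim_{L\to\infty}L\int R(T,x)\,\phi(x/L)\,dx
=\frac I\pi\sum_j\frac{\sigma_j}{\gamma_j(T)^{3/2}}\int_\R\frac{\phi}{X^2}
=\frac I\pi S_0\int_\R\frac\phi{X^2}+O(T^{-1}).$$
Thus, at time $T$, every limit point of $L\int u\,\phi(x/L)$ is within
$CT^{-1/2}\log T$ of the right-hand side of \eqref{tails}. By Lemma \ref{L:inv},
the same is true at any time $t$ of existence. Letting $T\to\infty$ proves
\eqref{tails}.
\end{proof}

\section{Construction of the multi-solitons}\label{S:ex}

Here, and only here, we use the weak continuity of the flow, see the final remark of
\cite{CK} and its use in \cite{MP}. It states the following. If $u_n$ are solutions
bounded in $C([t_1,t_2];H^{1/2})$ and $u_n(t_1)\rightharpoonup u_1$, then the
solution $u$ with $u(t_1)=u_1$ exists on $[t_1,t_2]$, and
$u_n(t)\rightharpoonup u(t)$ in $H^{1/2}$ for every $t\in[t_1,t_2]$.

\begin{proof}[Proof of Theorem \ref{TH2}(i)]
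Fix $\delta$ as in Proposition \ref{P:decay}, so small that the decomposition
\eqref{orto} is available in a neighborhood of the region described in \eqref{H}.
Fix $T_*\ge1/\delta$ so large that, for $t\ge T_*$, the bounds of that proposition
imply
\begin{equation}\label{strict}
\|\eps\|+\mu+|\dot{\mathbf x}-c|\le\delta/2 .
\end{equation}
Let $n>T_*$, and let $\xi$ belong to the closed unit ball of $\R^N$. Consider the
solution with final datum
$$ u(n)=\sum_j\sigma_jQ_{c_j}\big(\cdot-n(c_j+\delta\xi_j)\big).$$
Let $\tau(\xi)\in[T_*,n]$ be the least time such that this solution exists and
satisfies \eqref{H} on $[\tau(\xi),n]$. Then \eqref{strict} holds on that interval.
Set $p:=\mathbf x/t-c$. Whenever $|p|=\delta$,
\begin{equation}\label{transv}
\frac d{dt}|p|^2=\frac2t\big(p\cdot(\dot{\mathbf x}-c)-|p|^2\big)
\le-\frac{\delta^2}t<0 .
\end{equation}

Suppose that $\tau(\xi)>T_*$ for every $\xi$. By \eqref{strict}, we must have
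$|p(\tau(\xi))|=\delta$. By \eqref{transv} and the continuity of the flow, $\tau$ is
continuous, and $\tau(\xi)=n$ if $|\xi|=1$. So $\xi\mapsto p(\tau(\xi))/\delta$ is a
retraction of the ball onto its boundary, which contradicts Brouwer's theorem.

Hence, for each integer $n>T_*$, there is a solution $u_n$ which satisfies
\eqref{H}, and the estimates of Proposition \ref{P:decay}, on $[T_*,n]$. Along a
subsequence, $u_n(T_*)$ converges weakly in $H^{1/2}$, and the parameters converge
locally uniformly by the Arzel\`a--Ascoli theorem. By weak continuity, we obtain a
solution $u$ on $[T_*,\infty)$ and parameters such that $\|u-R\|\le Ct^{-3/2}$,
$|\gamma-c|\le C/t$ and $|\mathbf x/t-c|\le\delta$. This implies \eqref{out}.
\end{proof}

\section{Proof of Theorem \ref{TH} and of Corollary \ref{COR}}\label{S:end}

\begin{proof}[Proof of Theorem \ref{TH}]
Existence follows from Theorem \ref{TH2}(i) and the symmetry
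$u(t,x)\mapsto u(-t,-x)$.

We now prove \eqref{key} for an arbitrary outgoing $2$-soliton. With
$z:=c_2/c_1>1$ and $\sigma:=\sigma_1\sigma_2$, formula \eqref{def S} reads
$$ S_0=\frac{\sigma_1}{c_1^{3/2}}\big(1+\sigma z^{-3/2}\big)\ne0,\qquad
S_1=\frac{\sigma_1}{c_1^{3/2}}\,\frac{(z+1)(z^2+\sigma z^{-3/2})}{(z-1)^3}.$$
If $\sigma=1$, the last fraction exceeds $(z+1)/z$, and hence $1+z^{-3/2}$. If
$\sigma=-1$, it exceeds $(z+1)^2/(z-1)^2$, and hence $1$. In both cases
$S_1/S_0>1$. By \eqref{def A},
$$\frac{A_+}{A_-}=1-2\,\frac{S_1}{S_0}<-1,$$
which gives \eqref{key}.

Let $u$ be an incoming $2$-soliton. Then $M(u)=2M(Q)$ and $E(u)=0$. Applying Theorem
\ref{TH2}(iii) and \eqref{key} to $u(-t,-x)$, we see that $u$ satisfies
\eqref{tails} at all times of existence, with coefficients such that
$|A_-|>|A_+|$. Suppose that $u$ is also an outgoing $N$-soliton. Conservation of
mass forces $N=2$, and then $|A_+|>|A_-|$. This is a contradiction, because
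\eqref{tails} determines $A_\pm$.

Finally, suppose that \eqref{weak} holds. Then $u(t)$ is bounded in $H^{1/2}$ as
$t\to+\infty$. Also $|y_1-y_2|\to\infty$, since the two weak limits are not
translates of each other. Let $v(t):=u(t)-\sum_j\sigma_j'Q_{c_j'}(\cdot-y_j(t))$.
Since $v(t,\cdot+y_j(t))\rightharpoonup0$ for $j=1,2$,
$$2M(Q)=M(u)=2M(Q)+M(v)+o(1).$$
Thus $v\to0$ in $L^2$, and by interpolation in $L^4$. It follows that
$$0=E(u)=E(Q_{c_1'})+E(Q_{c_2'})+\tfrac12(Dv,v)+o(1)=\tfrac12(Dv,v)+o(1).$$
So $\|v\|\to0$, and $u$ is an outgoing $2$-soliton. We have just excluded this.
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR}]
In an elastic collision, $u(t,x)$ and $u(-t,-x)$ are outgoing $N$-solitons with the
same speeds and signs. By Theorem \ref{TH2}(iii), this forces $A_+=A_-$, that is,
$S_1=0$.

Suppose that the signs alternate. Changing $u$ into $-u$ if necessary, we may assume
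that $\sigma_j=(-1)^{N-j}$. Grouping the terms $(i,j)$ and $(j,i)$ in \eqref{def S},
we find
$$ S_1=\sum_{i=1}^{N-1}c_i^{-3/2}\sum_{j>i}(-1)^{j-i}f\Big(\frac{c_i}{c_j}\Big),
\qquad f(s):=\frac{1+s}{(1-s)^2}\cdot\frac{1-s^{7/2}}{1-s}.$$
Both factors of $f$ are positive and strictly increasing on $(0,1)$, the second one
by convexity of $s^{7/2}$. So each inner sum is alternating, with strictly
decreasing absolute values and a negative first term. Hence $S_1<0$.

For arbitrary signs, $S_1$ is real analytic on the connected set
$\{0<c_1<\dots<c_N\}$, so it suffices to show that it is not identically zero. Let
$c_1\to0$ with the other speeds fixed. The terms of \eqref{def S} with $i\ne1$ stay
bounded, while those with $i=1$ add up to
$$\frac{\sigma_1}{c_1^{3/2}}\sum_{j\ge2}(-1)^{N-j}
\Big(1+\frac{4c_1}{c_j}+O(c_1^2)\Big).$$
Since $\sum_{j\ge2}(-1)^{N-j}/c_j\ne0$, this expression is unbounded.
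\end{proof}

\appendix

\section{A formal interpretation of the tail}

The following picture is heuristic and is not used in the proofs.

Away from the solitons, the remainder $\eps$ is small and varies on the scale $t$.
Dispersion and nonlinearity are then negligible, and $\eps$ is at rest. One expects
$\eps\approx v_jx^{-2}$ between the $j$th and the $(j+1)$th soliton. Nothing may be
left behind the slowest soliton, so $v_0=0$.

At the critical power, a long wave that crosses a soliton keeps its amplitude and
changes its sign. The tails of the other solitons add a source to this transmission
law, which becomes
$$ v_j+v_{j-1}=-\frac{2I}\pi\sum_{i\ne j}\frac{\sigma_i}{c_i^{3/2}}\,
\frac{c_j^2(c_i+c_j)}{(c_j-c_i)^3}.$$
Solving the recursion gives $v_N=-2IS_1/\pi=A_+-A_-$. So two solitons can separate
without loss only if a suitable tail lies ahead of them, ready to be absorbed. Two
solitons coming from $t=-\infty$ leave such a tail behind them instead.

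\end{document}
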